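\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}

\title{\textbf{Second derivatives of solutions to degenerate obstacle problems in dimension three}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider, in dimension three, the obstacle problems
\[
\min\left\{\int_\Omega f(x,Dv)\,dx\,:\,v\ge\psi\right\},
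\]
where $f$ has $p$-growth, $p\ge2$, and may degenerate at the origin. If $x\mapsto D_\xi f(x,\xi)$ is of class $W^{1,r}$ for some $r>3$, we prove that $\psi\in W^{2,2}_\loc$ implies $u\in W^{2,2}_\loc$ for every solution $u$. The conclusion carries no weight and there is no upper bound on $p$. In particular, $p$-harmonic functions of three variables belong to $W^{2,2}_\loc$ for every $p$, whereas the classical range is $p<5$. We also show that an $\infty$-harmonic function of three variables with $C^2$ boundary values satisfies $|Du|^2\in W^{1,2}$. The main tool is an integral inequality obtained by applying Morse theory to all the functions $u(x)-\langle\xi,x\rangle$, $\xi\in\R^3$.
\end{abstract}

\noindent\emph{Mathematics Subject Classification.} 35J87, 49J40, 35J92, 35J94.

\section{Introduction}

This paper concerns the existence of square integrable second derivatives for the solutions of
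\begin{equation}\label{problem}
\min\left\{\int_\Omega f(x,Dv)\,dx\,:\,v\in\mathcal K_\psi(\Omega)\right\},\qquad
\mathcal K_\psi(\Omega)=\{v\in W^{1,p}_\loc(\Omega):v\ge\psi\text{ a.e.}\}.
\end{equation}
Here $\Omega\subset\R^n$ is open, $\psi$ is the obstacle, and minimality refers to compactly supported perturbations. Setting $A=D_\xi f$, we call $u\in\mathcal K_\psi(\Omega)$ a solution if
\begin{equation}\label{VI}
\int_\Omega\langle A(x,Du),D(\varphi-u)\rangle\,dx\ge0
\end{equation}
for all $\varphi\in\mathcal K_\psi(\Omega)$ such that $\varphi-u$ has compact support.

Let $p\ge2$, $0\le\mu\le1$ and $\nu,L,\ell>0$. For almost all $x,y\in\Omega$ and all $\xi,\eta\in\R^n$ we require
\begin{align}
\langle A(x,\xi)-A(x,\eta),\xi-\eta\rangle&\ge\nu|\xi-\eta|^2(\mu^2+|\xi|^2+|\eta|^2)^{\frac{p-2}2},\tag{A1}\\
|A(x,\xi)-A(x,\eta)|&\le L|\xi-\eta|(\mu^2+|\xi|^2+|\eta|^2)^{\frac{p-2}2},\tag{A2}\\
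|A(x,\xi)|&\le\ell(\mu^2+|\xi|^2)^{\frac{p-1}2},\tag{A3}\\
|A(x,\xi)-A(y,\xi)|&\le(\kappa(x)+\kappa(y))|x-y|(\mu^2+|\xi|^2)^{\frac{p-1}2}.\tag{A4}
\end{align}
When $\kappa\in L^r_\loc$, the last condition expresses a $W^{1,r}$ dependence on $x$, see \cite{Haj}.

Much work has been devoted to the question of how the differentiability of $D\psi$ passes to $Du$. Eleuteri and Passarelli di Napoli \cite{EP} obtained
\begin{equation}\label{weighted}
(\mu^2+|Du|^2)^{\frac{p-2}4}Du\in W^{1,2}_\loc(\Omega)
\end{equation}
from $\kappa\in L^n_\loc$ and $D\psi\in W^{1,p}_\loc$. Caselli, Gentile and Giova \cite{CGG}, whose paper is the starting point of the present one, reached the same conclusion for bounded obstacles with $\kappa\in L^{p+2}_\loc$ and $D\psi\in W^{1,(p+2)/2}_\loc$. For other growth conditions and for fractional differentiability we refer to \cite{GG,GGT,GiGrT,Gr}. In the degenerate case $\mu=0$, $p>2$, however, \eqref{weighted} does not imply that $Du$ is weakly differentiable, because the weight vanishes at the critical points of $u$.

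Whether the weight can be removed is an old question, even for $p$-harmonic functions. In the plane the answer is positive, since the gradient is quasiregular \cite{BI}. For $n\ge3$, Manfredi and Weitsman \cite{MW} proved in 1988 that $p$-harmonic functions belong to $W^{2,2}_\loc$ if
\[
1<p<3+\frac2{n-2}.
\]
The weighted estimates of Dong, Peng, Zhang and Zhou \cite{DPZZ} and of Sarsa \cite{Sa} lead to the same range. For $n=3$ they give $|Du|^\beta Du\in W^{1,2}_\loc$ when $\beta>(p-5)/4$, which allows $\beta=0$ only if $p<5$. This value is a natural limit for arguments based on pointwise inequalities for the Hessian: for $p>5$ the fundamental solution $|x|^{(p-3)/(p-1)}$ belongs to $W^{2,2}_\loc(\R^3)$ and satisfies the equation almost everywhere.

We answer the question in dimension three, for all $p\ge2$ and for the whole class of problems above.

\begin{thm}\label{thm1}
Let $n=3$ and $p\ge2$. Let $A=D_\xi f$ satisfy (A1)--(A4) with $\kappa\in L^r_\loc(\Omega)$ for some $3<r<\infty$, and let $u\in\mathcal K_\psi(\Omega)$ solve \eqref{VI}. Then
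\[
\psi\in W^{2,2}_\loc(\Omega)\quad\Longrightarrow\quad u\in W^{2,2}_\loc(\Omega).
\]
There are $c,\omega_0>0$, depending only on $p,r,\nu,L,\ell$, such that
\begin{equation}\label{estimate}
\int_{B_{R/2}}|D^2u|^2dx\le c\int_{B_R}\left[|D^2\psi|^2+\frac{\mu^2+|Du|^2+|D\psi|^2}{R^2}+\frac{u^2+\psi^2}{R^4}\right]dx
\end{equation}
whenever $B_{2R}\Subset\Omega$ and $R^{1-3/r}\|\kappa\|_{L^r(B_{2R})}\le\omega_0$.
\end{thm}

A weak solution of $\Div A(x,Du)=0$ is locally bounded, so it locally solves \eqref{VI} with a constant obstacle. Together with \cite{MW} for $p<2$, this gives the following.

\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{thm1} on $A$, weak solutions of $\Div A(x,Du)=0$ belong to $W^{2,2}_\loc(\Omega)$. For every $1<p<\infty$, the $p$-harmonic functions in an open subset of $\R^3$ belong to $W^{2,2}_\loc$.
\end{corollary}

To our knowledge, the last statement is new for $p\ge5$. The hypotheses on $\kappa$ and $\psi$ in Theorem \ref{thm1} do not involve $p$, and for $n=3$ they follow from those of \cite{CGG}. No exponent $r<3$ is admissible. Indeed, $u=x_1|x|^{-1/2}\notin W^{2,2}_\loc(\R^3)$ solves the linear equation with coefficient matrix $\frac38\Id+\frac58\,x\otimes x/|x|^2$, for which $\kappa=c/|x|$.

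The method also gives a bound that is uniform in $p$.

\begin{thm}\label{thm2}
Let $\Omega\subset\R^3$ be a smooth bounded domain and let $u_0\in C^2(\overline\Omega)$. For $2\le p\le\infty$, let $u_p$ be the $p$-harmonic function with boundary values $u_0$. Then $|Du_p|^2\in W^{1,2}(\Omega)$ and
\[
\int_\Omega\big|D|Du_p|^2\big|^2dx\le C(\Omega,\|u_0\|_{C^2}).
\]
Moreover, $\langle D|Du_\infty|^2,Du_\infty\rangle=0$ almost everywhere in $\Omega$.
\end{thm}

Here $u_\infty$ is the viscosity solution of $\Delta_\infty u:=\langle D^2u\,Du,Du\rangle=0$. In the plane, the Sobolev regularity of $|Du_\infty|$ is due to Koch, Zhang and Zhou \cite{KZZ}. Their estimate is interior, while ours uses the boundary values. The recent preprint \cite{OAI} gives interior $C^{1,\alpha}$ estimates for $\infty$-harmonic functions in all dimensions $n\ge3$. These do not imply Theorem \ref{thm2} and are not used here.

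We now describe the proof. For a compactly supported function $w$ on $\R^3$ and a matrix field $M$, we write
\[
\int_{\R^3}M(Dw):\cof D^2w\,dx=\int_{\R^3}(\Div\Div M)(\xi)\,S(\xi)\,d\xi,
\]
where $S(\xi)$ is an alternating sum of the critical values of $w(x)-\langle\xi,x\rangle$. In dimension three, Morse theory bounds $S(\xi)$ from above in terms of the local extrema alone. For a solution of \eqref{VI}, these extrema are controlled by the obstacle and by $\kappa$. It remains to find a bounded $M$, with $\Div\Div M\ge0$, for which the left-hand side controls $\int|D^2w|^2$. We construct it by solving a linear elliptic equation in the variable $\xi$.

The use of the Euler characteristic of level sets in Hessian estimates comes from Stern's work on harmonic functions and scalar curvature \cite{St}; see \cite{AMMO} for $p$-harmonic potentials with $p<3$. Those papers use the level sets of the solution itself. Here we average over all its linear perturbations, which makes it possible to treat general operators and $W^{2,2}$ obstacles. Integrating the number of components of level sets is an idea of Kronrod \cite{Kr}. Our argument does not cover dimensions $n\ge4$, nor the endpoint $r=3$.

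\section{Notations and preliminary results}

From now on $n=3$. The constants $c,C$ may change from line to line. We write $X:Y=\tr(X^TY)$, $\Div\Div M=\sum_{i,j}\partial_i\partial_jM_{ij}$ and
\[
\lambda(\xi)=(\mu^2+|\xi|^2)^{1/2},\qquad [w]=\sup_{x\ne y}\frac{|w(x)-w(y)|}{|x-y|^{1/2}}.
\]
For a symmetric matrix, $X>0$ means that $X$ is positive definite. The cofactor matrix of a symmetric $3\times3$ matrix satisfies $X\cof X=(\det X)\Id$ and $X^2-(\tr X)X=\cof X-\tr(\cof X)\Id$, as one checks by diagonalizing $X$. Hence, for symmetric $b$,
\begin{equation}\label{algebra}
\big(X-(\tr X)\Id\big):(bX)=b:X^2-(\tr X)(b:X)=\big(b-(\tr b)\Id\big):\cof X .
\end{equation}
The rows of $\cof D^2w$ and those of $D^2w-\Delta w\,\Id$ are divergence free.

We shall use the inequalities of Sobolev, Morrey and Agmon in the form
\begin{align}
\|Dw\|_{L^6}+[w]+\osc w&\le c\|D^2w\|_{L^2}&&\text{for }w\in W^{2,2}_0(B_1),\label{sobolev}\\
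\|u\|^2_{L^\infty(B_t)}&\le c\|u\|_{W^{1,2}(B_t)}\|u\|_{W^{2,2}(B_t)}&&\text{for }\tfrac12\le t\le1,\label{agmon}
\end{align}
and the following iteration lemma \cite[Lemma 6.1]{Giu}.

\begin{lemma}\label{iteration}
Let $\Phi\ge0$ be bounded on $[\frac12,1]$, and let $0<\vartheta<1$, $\gamma>0$, $H\ge0$. If $\Phi(s)\le\vartheta\Phi(t)+H(t-s)^{-\gamma}$ for $\frac12\le s<t\le1$, then $\Phi(\frac12)\le c(\vartheta,\gamma)H$.
\end{lemma}

The a priori estimate will be proved for smooth operators such that $D_\xi A$ is symmetric and
\begin{equation}\label{smooth}
|A|\le K\lambda^{p-1},\qquad K^{-1}\lambda^{p-2}\Id\le D_\xi A\le K\lambda^{p-2}\Id,\qquad|D_xA|\le K\kappa(x)\lambda^{p-1}.
\end{equation}
For these we need the following classical fact.

\begin{thm}\label{classical}
Let $A$ and $\psi$ be smooth, and let \eqref{smooth} hold with $\mu>0$ and $\kappa$ bounded. Then every solution of \eqref{VI} belongs to $W^{2,4}_\loc$, and
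\begin{equation}\label{pointwise}
\Div A(x,Du)\le0\ \text{ a.e.},\qquad\Div A(x,Du)=0\ \text{ a.e. in }\{u>\psi\}.
\end{equation}
\end{thm}

Indeed, the Lewy--Stampacchia inequality $0\le-\Div A(x,Du)\le(-\Div A(x,D\psi))^+$ shows that $u$ solves an equation with locally bounded right-hand side. Thus $u\in C^{1,\alpha}_\loc\cap W^{2,2}_\loc$ by \cite{To}, and the linear theory \cite[Chapter 9]{GT} gives $u\in W^{2,4}_\loc$.

\subsection{Critical values}

For $w\in C^\infty_0(\R^3)$ and $\xi\in\R^3$, put $w_\xi(x)=w(x)-\langle\xi,x\rangle$. We call $\xi$ \emph{regular} if it is a nonzero regular value of $Dw$. By Sard's theorem, almost every $\xi$ is regular. In that case $w_\xi$ has finitely many critical points, all nondegenerate, and we define
\[
S(\xi)=-\sum_{Dw(x)=\xi}(-1)^{\ind x}\,w_\xi(x),\qquad\Pi_w(\xi)=\int_\R N_w(\xi,t)\,dt.
\]
Here $\ind x$ is the number of negative eigenvalues of $D^2w(x)$, and $N_w(\xi,t)$ is the number of bounded connected components of $\{w_\xi>t\}$.

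\begin{lemma}\label{identity}
If $w\in C_0^\infty(\R^3)$ and $M\in C^2(\R^3,\R^{3\times3})$, then
\[
\int_{\R^3}M(Dw):\cof D^2w\,dx=\int_{\R^3}(\Div\Div M)(\xi)\,S(\xi)\,d\xi .
\]
\end{lemma}

\begin{proof}
Let $X=D^2w$ and $w^*=\langle x,Dw\rangle-w$, so that $Dw^*=Xx$. For every $C^1$ vector field $V$,
\begin{equation}\label{piola}
\Div\big(\cof X\;V(Dw)\big)=(\Div V)(Dw)\det X .
\end{equation}
Set $W_i=\sum_j\partial_jM_{ij}$. We apply \eqref{piola} to the $i$-th row of $M$, multiply by $x_i$, integrate by parts and sum over $i$. We then apply it to $W$, multiply by $w^*$ and integrate by parts. This gives, in turn,
\[
\int M(Dw):\cof X\,dx=-\int\langle x,W(Dw)\rangle\det X\,dx=\int w^*\,(\Div W)(Dw)\det X\,dx .
\]
At a nondegenerate point with $Dw(x)=\xi$ we have $w^*(x)=-w_\xi(x)$, and the sign of $\det X$ is $(-1)^{\ind x}$. The area formula for $Dw$ concludes the proof.
\end{proof}

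The next lemma is the topological step of the argument.

\begin{lemma}\label{morse}
If $w\in C_0^\infty(\R^3)$ and $\xi$ is regular, then $S(\xi)\le\Pi_w(\xi)+\Pi_{-w}(-\xi)$.
\end{lemma}

\begin{proof}
The set $E_t=\{w_\xi\le t\}$ is a half-space when $|t|$ is large. Outside a compact set $Dw_\xi$ is a nonzero constant, so the deformation arguments of Morse theory \cite[\S3]{Mi} apply without change. Up to homotopy, crossing a critical point of index $k$ attaches a $k$-cell to $E_t$. For regular values $t$, the Euler characteristic is therefore
\[
\chi(E_t)=1+\sum_{Dw(x)=\xi,\ w_\xi(x)<t}(-1)^{\ind x}.
\]
Taking $t$ large shows that the sum of $(-1)^{\ind x}$ over all critical points vanishes. Hence
\begin{equation}\label{euler}
S(\xi)=\int_\R\big(\chi(E_t)-1\big)\,dt .
\end{equation}

Fix a regular value $t$. Let $B$ be a closed ball, centered on the plane $\{-\langle\xi,x\rangle=t\}$, whose interior contains the support of $w$. Then $E_t$ deformation retracts radially onto $E_t\cap B$, which is a compact manifold with corners. Let $b_k$ be its Betti numbers.

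The set $E_t$ has exactly one unbounded component. Thus $b_0-1$ is the number of bounded components of $\{w_\xi<t\}$, that is, $b_0-1=N_{-w}(-\xi,-t)$. By Alexander duality \cite[Corollary 3.45]{Hat}, $b_3=0$ and $b_2$ is the number of bounded components of $\R^3\setminus(E_t\cap B)$. These are the bounded components of $\{w_\xi>t\}$, so $b_2=N_w(\xi,t)$. We obtain
\[
\chi(E_t)-1=b_0-1-b_1+b_2\le N_{-w}(-\xi,-t)+N_w(\xi,t),
\]
and the claim follows from \eqref{euler}.
\end{proof}

\begin{lemma}\label{count}
For every $\phi\in C_0^\infty(\R^3)$ there is a measurable function $P_\phi$ such that $\Pi_\phi\le P_\phi$ almost everywhere and
\[
\int_{\R^3}\frac{P_\phi(\xi)}{|\xi|^2}\,d\xi\le c\int_{\R^3}|D^2\phi|^2dx,
\]
where $c$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $\xi$ be regular for $\phi$, and let $t$ be a regular value of $\phi_\xi$. The bounded components $U$ of $\{\phi_\xi>t\}$ have smooth, pairwise disjoint boundaries. Given a unit vector $e$, we have $D\phi_\xi/|D\phi_\xi|=e$ at any point of $\overline U$ that minimizes $\langle x,e\rangle$. So the Gauss map of each $\partial U$ covers the hemisphere $\{\langle e,\xi\rangle>0\}$. Its Jacobian is at most $|D^2\phi|^2/|D\phi-\xi|^2$. With $\Gamma_\xi=\{x:\langle D\phi(x)-\xi,\xi\rangle>0\}$, the area formula yields
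\[
2\pi N_\phi(\xi,t)\le\int_{\{\phi_\xi=t\}\cap\Gamma_\xi}\frac{|D^2\phi|^2}{|D\phi-\xi|^2}\,d\mathcal H^2 .
\]
By the coarea formula,
\[
\Pi_\phi(\xi)\le P_\phi(\xi):=\frac1{2\pi}\int_{\Gamma_\xi}\frac{|D^2\phi|^2}{|D\phi-\xi|}\,dx .
\]
On $\Gamma_\xi$ we have $|\xi|<|D\phi|$. The conclusion follows from Fubini's theorem, because
\[
\int_{\{|\xi|<|z|\}}\frac{d\xi}{|\xi|^2\,|z-\xi|}
\]
is finite and, by rotation and scaling, independent of $z\in\R^3\setminus\{0\}$.
\end{proof}

We can now prove the two inequalities on which the theorems rest.

\begin{proposition}\label{key}
{\rm(i)} For every $w\in C_0^\infty(\R^3)$,
\begin{equation}\label{key1}
\int_{\R^3}\big(|D^2w\,Dw|^2-\Delta w\,\Delta_\infty w\big)dx\le6\,\osc w\int_{\{D^2w>0\}\cup\{D^2w<0\}}|\det D^2w|\,dx .
\end{equation}
{\rm(ii)} Let $\mu>0$, and let $M\in C^2(\R^3,\R^{3\times3})$ satisfy $0\le\Div\Div M\le\lambda^{-2}$. Let $\phi^-\le w\le\phi^+$ be compactly supported functions in $W^{2,4}(\R^3)$, and set
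\[
\mathcal G=\{w>\phi^-,\ D^2w<0\}\cup\{w<\phi^+,\ D^2w>0\},\qquad\Lambda=\mu\osc w+[w]^2 .
\]
Then, with an absolute constant $c$,
\begin{equation}\label{key2}
\int_{\R^3}M(Dw):\cof D^2w\,dx\le c\int_{\R^3}\big(|D^2\phi^-|^2+|D^2\phi^+|^2\big)dx+\Lambda\int_{\mathcal G}\frac{|\det D^2w|}{\lambda(Dw)^3}\,dx .
\end{equation}
\end{proposition}

\begin{proof}
Let $w$ be smooth, let $\xi$ be regular, and put $Q_\xi=\{x:Dw(x)=\xi,\ D^2w(x)<0\}$. In each bounded component $U$ of $\{w_\xi>t\}$ choose a maximum point $x_U$ of $w_\xi$. These points are distinct and belong to $Q_\xi$. The half-line from $x_U$ in the direction $-\xi$ leaves $U$. Hence, for some $s>0$, the height $\tau_U=w_\xi(x_U)-t>0$ satisfies
\[
\tau_U=w(x_U)-w\Big(x_U-s\frac\xi{|\xi|}\Big)-s|\xi| .
\]
Since $[w]s^{1/2}-s|\xi|\le[w]^2/(4|\xi|)$ and $\lambda(\xi)\le\mu+|\xi|$, we get
\begin{equation}\label{height}
\tau_U\le\osc w,\qquad\tau_U\le\frac\Lambda{\lambda(\xi)} .
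\end{equation}

(i) By the first bound in \eqref{height}, a given $x\in Q_\xi$ can occur as $x_U$ only for $t$ in an interval of length $\osc w$. Thus $\Pi_w(\xi)\le(\osc w)\,\#Q_\xi$, and the same holds for $-w$. Take $M(\xi)=\xi\otimes\xi-|\xi|^2\Id$. Then $\Div\Div M=6$, and by \eqref{algebra} the integrand on the left of \eqref{key1} equals $M(Dw):\cof D^2w$. Lemmas \ref{identity} and \ref{morse} and the area formula give \eqref{key1}.

(ii) Assume first that $w$ and $\phi^\pm$ are smooth, and fix $\sigma>0$. Suppose that $w(x_U)\le\phi^-(x_U)+\sigma$ and $\tau_U>\sigma$. Then $x_U\in\{\phi^-_\xi>t\}\subset\{w_\xi>t\}$, so $U$ contains a component of $\{\phi_\xi^->t\}$, which must be bounded. There are at most $N_{\phi^-}(\xi,t)$ such sets $U$. For each of the others, either $\tau_U\le\sigma$, or $w(x_U)>\phi^-(x_U)+\sigma$, in which case we use the second bound in \eqref{height}. Integrating in $t$, we find for almost every $\xi$
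\[
\Pi_w(\xi)\le P_{\phi^-}(\xi)+\sigma\,\#Q_\xi+\frac\Lambda{\lambda(\xi)}\,\#\big(Q_\xi\cap\{w>\phi^-+\sigma\}\big).
\]
The pair $-\phi^+\le-w$ gives the analogous bound for $\Pi_{-w}(-\xi)$. We insert both bounds in Lemma \ref{morse}, multiply by $\Div\Div M$ and integrate in $\xi$. Since $\lambda^{-2}\le\min\{|\xi|^{-2},\mu^{-2}\}$, Lemmas \ref{identity} and \ref{count} and the area formula give
\begin{align}
\int M(Dw):\cof D^2w\,dx\le{}&c\int\big(|D^2\phi^-|^2+|D^2\phi^+|^2\big)dx+\frac\sigma{\mu^2}\int|\det D^2w|\,dx\notag\\
&+\Lambda\int_{\{w>\phi^-+\sigma\}}\frac{\det_+(-D^2w)}{\lambda(Dw)^3}\,dx+\Lambda\int_{\{w<\phi^+-\sigma\}}\frac{\det_+(D^2w)}{\lambda(Dw)^3}\,dx.\label{keysigma}
\end{align}
Here $\det_+X=\det X$ if $X>0$, and $\det_+X=0$ otherwise. This function is continuous and has cubic growth.

In the general case we apply \eqref{keysigma} to the mollifications $\phi_j^-\le w_j\le\phi^+_j$, which converge in $W^{2,4}$ and in $C^1$. Mollification does not increase $\Lambda$. For large $j$ we have $\{w_j>\phi_j^-+\sigma\}\subset\{w>\phi^-\}$ and $\{w_j<\phi_j^+-\sigma\}\subset\{w<\phi^+\}$. Letting $j\to\infty$ and then $\sigma\to0$, we obtain \eqref{key2}.
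\end{proof}

\subsection{A weight in the gradient variable}

We next construct the matrix field to be used in \eqref{key2}.

\begin{lemma}\label{weight}
Let $p\ge2$ and $\mu>0$, and let $F\in C^\infty(\R^3)$ satisfy
\[
|DF|\le K\lambda^{p-1},\qquad K^{-1}\lambda^{p-2}\Id\le D^2F\le K\lambda^{p-2}\Id .
\]
There are $c\ge1$ and $\theta\in(0,1)$, depending only on $p$ and $K$, with the following property. For every $\delta\in(0,\frac14)$ there exist $G,h\in C^\infty(\R^3)$ such that
\begin{equation}\label{hbounds}
|DF-DG|\le c\,\delta\lambda^{p-1},\qquad c^{-1}\lambda^{2-p}\le h\le c\lambda^{2-p},\qquad|Dh|\le c\,\delta^{\theta-1}\lambda^{1-p},
\end{equation}
and such that $M=h\,(D^2G-\Delta G\,\Id)$ satisfies $0\le\Div\Div M\le\lambda^{-2}$.
\end{lemma}

\begin{proof}
Replacing $F,G,h$ by $\mu^{-p}F(\mu\,\cdot)$, $\mu^{-p}G(\mu\,\cdot)$, $\mu^{p-2}h(\mu\,\cdot)$, we may assume $\mu=1$.

\emph{Construction of $G$.} Put $\bar\xi=(\xi,1)\in\R^4$, so that $|\bar\xi|=\lambda(\xi)$. Let $T_0=(\Id\,|\,0)\in\R^{3\times4}$, let $\rho_\delta$ be a standard mollifier of radius $\delta$ on $\R^{3\times4}$, and define
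\[
G(\xi)=\int F(T\bar\xi)\,\rho_\delta(T-T_0)\,dT .
\]
If $T'$ denotes the first three columns of $T$, then
\[
DG=\int(T')^TDF(T\bar\xi)\,\rho_\delta(T-T_0)\,dT,\qquad D^2G=\int(T')^TD^2F(T\bar\xi)\,T'\rho_\delta(T-T_0)\,dT .
\]
In these integrals $|T'-\Id|\le\delta$ and $|T\bar\xi-\xi|\le\delta\lambda(\xi)$, so $\lambda(T\bar\xi)$ is comparable to $\lambda(\xi)$. This proves the first bound in \eqref{hbounds}, and shows that the eigenvalues of $D^2G$ are comparable to $\lambda^{p-2}$.

The derivative of $D^2F(T\bar\xi)$ with respect to $\xi_k$ equals its derivative with respect to $T$ along the vector field $T\mapsto\lambda(\xi)^{-2}(Te_k)\otimes\bar\xi$. On the support of the kernel, this field and its derivatives are bounded by $c/\lambda(\xi)$. An integration by parts in $T$ therefore gives $|D^3G|\le c\,\delta^{-1}\lambda^{p-3}$. Consequently $b=\Delta G\,\Id-D^2G$ satisfies
\begin{equation}\label{b}
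c^{-1}\lambda^{p-2}\Id\le b\le c\lambda^{p-2}\Id,\qquad|Db|\le c\,\delta^{-1}\lambda^{p-3}.
\end{equation}
Since $b$ is symmetric and divergence free, $\Div\Div M=-\Div(b\,Dh)$. If $p=2$ we take $h=1$ and the proof is complete.

\emph{Construction of $h$ for $p>2$.} We solve
\begin{equation}\label{heq}
-\Div(b\,Dh)=\lambda^{-2}\qquad\text{in }\R^3 .
\end{equation}
From $\Div(\lambda^{p-4}\xi)\ge\lambda^{p-4}$ and an integration by parts we get Hardy's inequality
\begin{equation}\label{hardy}
\int\lambda^{p-4}v^2\,d\xi\le4\int\lambda^{p-2}|Dv|^2d\xi
\end{equation}
for compactly supported $v\in W^{1,2}(\R^3)$. Let $U_j=\{2^j\le\lambda<2^{j+1}\}$ for $j\ge0$. For $N$ large, let $h_k\in W^{1,2}_0(B_N)$ be the solution of $-\Div(b\,Dh_k)=\lambda^{-2}\mathbf 1_{U_k}$. It is nonnegative and increases with $N$.

Let $j\ge k$, $N\ge2^{j+2}$ and $m=\inf_{U_j}h_k$. Testing the equation with $\min\{h_k,m\}$ and using \eqref{hardy}, we obtain
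\[
m^2\,2^{j(p-1)}\le c\,m\int_{U_k}\lambda^{-2}d\xi\le c\,m\,2^k .
\]
The connected set $U_j$ is covered by a bounded number of balls of radius $2^{j-5}$ centered in $U_j$. We apply Harnack's inequality \cite[Theorems 8.17 and 8.18]{GT} on them. The right-hand side of the equation contributes $c\,2^{j(2-p)}$, and only if $j\le k+1$. Hence
\[
h_k\le c\,2^{k-j}\,2^{j(2-p)}\qquad\text{in }U_j,\quad j\ge k .
\]
By the maximum principle, $h_k\le c\,2^{k(2-p)}$ in $U_j$ for $j<k$. We let $N\to\infty$ and set $h=\sum_kh_k$. Since $p>2$, the two bounds sum to $h\le c\lambda^{2-p}$. The function $h$ solves \eqref{heq}, so it is smooth.

Finally, fix $\xi_0$ and put $\varrho=\lambda(\xi_0)/2$. In $B_\varrho(\xi_0)$ the matrix $\varrho^{2-p}b$ is uniformly elliptic, and $h$ lies above the solution of \eqref{heq} with zero boundary values on this ball. The Green function is comparable in the interior to that of the Laplacian \cite{LSW}, whence $h(\xi_0)\ge c^{-1}\varrho^{2-p}$. By the De Giorgi--Nash theorem \cite[Theorem 8.24]{GT}, the oscillation of $h$ on $B_{\delta\varrho}(\xi_0)$ is at most $c\,\delta^\theta\varrho^{2-p}$. When this smaller ball is rescaled to unit size, \eqref{b} bounds the Lipschitz constant of $\varrho^{2-p}b$ independently of $\delta$. The interior gradient estimate \cite[Theorem 8.32]{GT} then gives $|Dh(\xi_0)|\le c\,\delta^{\theta-1}\varrho^{1-p}$.
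\end{proof}

\section{Proof of Theorem \ref{thm1}}

We first prove \eqref{estimate} for smooth nondegenerate problems, with constants independent of $\mu$. We then remove the additional assumptions.

\begin{proof}
{\bf Step 1: The a priori estimate.} Let $A$ and $\psi$ be smooth, let $D_\xi A$ be symmetric, and let \eqref{smooth} hold with $\mu>0$. Let $u\in W^{2,4}(B_R)$ satisfy $u\ge\psi$ and \eqref{pointwise}. We claim that \eqref{estimate} holds if
\[
\omega:=R^{1-3/r}\|\kappa\|_{L^r(B_R)}\le\omega_0 .
\]
In this step $\omega_0\le1$ and all the constants $c$ depend only on $p,r,K$.

After a translation and the scaling $u\mapsto u(R\,\cdot)/R$, $\psi\mapsto\psi(R\,\cdot)/R$, we may assume that the ball is $B_1(0)$. H\"older's and Morrey's inequalities give
\begin{equation}\label{small}
\|\kappa\|_{L^3(B_1)}\le c\,\omega,\qquad|A(x,\xi)-A(0,\xi)|\le c\,\omega\,\lambda(\xi)^{p-1}\quad\text{for }x\in B_1 .
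\end{equation}
Write $A(0,\cdot)=DF$, and let $G,h,M$ be given by Lemma \ref{weight}, with $\delta$ to be chosen.

Fix $\frac12\le s<t\le1$ and put $s'=(s+t)/2$. Take cut-off functions $\eta\in C_0^\infty(B_t)$ and $\zeta\in C_0^\infty(B_{s'})$ with values in $[0,1]$, such that $\eta=1$ on $B_{s'}$, $\zeta=1$ on $B_s$, and $|D^i\eta|+|D^i\zeta|\le c(t-s)^{-i}$ for $i=1,2$. With $k=\sup_{B_t}|u|$, define
\[
w=\eta u,\qquad\phi^-=(\eta-\zeta)u+\zeta\psi,\qquad\phi^+=(\eta-\zeta)u+\zeta k .
\]
Then
\begin{equation}\label{order}
w-\phi^-=\zeta(u-\psi)\ge0,\qquad\phi^+-w=\zeta(k-u)\ge0 .
\end{equation}
We use the notation
\begin{gather*}
X=D^2w,\qquad\mathcal E=\int_{B_1}|X|^2dx,\qquad\mathcal U=B_s\cap\{u>\psi\},\\
\mathcal D=\mu^2+\|u\|^2_{W^{1,2}(B_1)}+\|\psi\|^2_{W^{2,2}(B_1)},\qquad
\mathcal J=\int_{B_t\setminus B_s}|D^2u|^2dx+\frac{k^2+\mathcal D}{(t-s)^4}.
\end{gather*}
Since $\eta-\zeta=0$ on $B_s$ and $D^2u=D^2\psi$ almost everywhere on $\{u=\psi\}$,
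\begin{equation}\label{outside}
\int_{B_1}\big(|D^2\phi^-|^2+|D^2\phi^+|^2\big)dx+\int_{B_1\setminus\mathcal U}|X|^2dx\le c\,\mathcal J .
\end{equation}
By \eqref{sobolev}, \eqref{small} and H\"older's inequality with exponents $(3,6,2)$,
\begin{equation}\label{lower}
\int_{B_1}\kappa\,\lambda(Dw)|X|\,dx\le c\,\omega(\mathcal E+\mu^2),\qquad\Lambda=\mu\osc w+[w]^2\le c(\mathcal E+\mu^2).
\end{equation}

In what follows, functions of $\xi$ are evaluated at $Dw(x)$. Set
\[
a=D_\xi A(x,Dw),\qquad Y=X-(\tr X)\Id,\qquad Z=A(x,Dw)-DG(Dw).
\]
The matrix $Y$ is divergence free and compactly supported in $B_1$, and $hZ\in W^{1,2}(B_1)$. Therefore $\int Y:D(hZ)\,dx=0$. We have
\[
D(hZ)=h\,(aX-D^2G\,X+D_xA)+Z\otimes(X\,Dh).
\]
Applying \eqref{algebra} with $b=a$ and with $b=D^2G$, we obtain
\begin{align}
I&:=\int_{B_1}h\,\big[a:X^2-(\tr X)(a:X)\big]dx\notag\\
&\phantom{:}=\int_{B_1}M:\cof X\,dx-\int_{B_1}h\,Y:D_xA\,dx-\int_{B_1}\langle YZ,X\,Dh\rangle\,dx=:II+III+IV.\label{split}
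\end{align}

By \eqref{smooth} and \eqref{hbounds}, $c^{-1}\Id\le ha\le c\,\Id$. On $\mathcal U$ we have $w=u$, and \eqref{pointwise} gives $h|a:X|\le c\kappa\lambda$. Elsewhere $h|a:X|\le c|X|$. Thus \eqref{outside} and \eqref{lower} imply
\begin{equation}\label{I}
I\ge c^{-1}\mathcal E-c\,\omega(\mathcal E+\mu^2)-c\,\mathcal J .
\end{equation}

To estimate $II$ we apply Proposition \ref{key}(ii). By \eqref{order}, the set $\mathcal G$ is contained in $B_{s'}$, where $w=u$. On $\{w>\phi^-,\ X<0\}$ we have $u>\psi$, so \eqref{pointwise} gives
\[
K^{-1}\lambda^{p-2}|X|\le-a:X\le c\kappa\lambda^{p-1}.
\]
On $\{w<\phi^+,\ X>0\}$, the inequality in \eqref{pointwise} gives
\[
K^{-1}\lambda^{p-2}|X|\le a:X\le c\kappa\lambda^{p-1}.
\]
Hence $|\det X|\le c\kappa^3\lambda^3$ almost everywhere on $\mathcal G$. From \eqref{key2}, \eqref{small}, \eqref{outside} and \eqref{lower} we get
\begin{equation}\label{II}
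II\le c\,\mathcal J+c\,\omega^3(\mathcal E+\mu^2).
\end{equation}

For the last two terms, we have $h|D_xA|\le c\kappa\lambda$. Moreover $|Z|\le c(\omega+\delta)\lambda^{p-1}$ by \eqref{small} and \eqref{hbounds}. Therefore
\begin{equation}\label{III}
|III|\le c\,\omega(\mathcal E+\mu^2),\qquad|IV|\le c\,(\omega+\delta)\,\delta^{\theta-1}\mathcal E .
\end{equation}

Inserting \eqref{I}, \eqref{II} and \eqref{III} in \eqref{split}, we arrive at
\[
\mathcal E\le c\,\mathcal J+c_0\big(\delta^\theta+\omega\,\delta^{\theta-1}\big)(\mathcal E+\mu^2),
\]
where $c_0$ does not depend on $\delta$. We choose $\delta$ with $c_0\delta^\theta\le\frac14$, and then $\omega_0$ with $c_0\omega_0\delta^{\theta-1}\le\frac14$. Since $\mu^2\le\mathcal J$, it follows that $\mathcal E\le c_1\mathcal J$.

Let $\Phi(t)=\int_{B_t}|D^2u|^2dx$. By \eqref{agmon} and Young's inequality,
\[
\frac{c_1k^2}{(t-s)^4}\le\frac12\Phi(t)+\frac{c\,\mathcal D}{(t-s)^8}.
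\]
Since $\Phi(s)\le\mathcal E$, we deduce
\[
\Phi(s)\le c_1\big(\Phi(t)-\Phi(s)\big)+\frac12\Phi(t)+\frac{c\,\mathcal D}{(t-s)^8},
\]
and so
\[
\Phi(s)\le\frac{c_1+\frac12}{c_1+1}\,\Phi(t)+\frac{c\,\mathcal D}{(t-s)^8}.
\]
Lemma \ref{iteration} gives $\Phi(\frac12)\le c\,\mathcal D$. Scaling back, we obtain \eqref{estimate}.

\medskip
{\bf Step 2: The approximation.} Let now $A$, $\psi$, $u$ and $B_{2R}$ be as in the theorem. By (A4) and \cite{Haj}, $A(\cdot,\xi)\in W^{1,r}_\loc$ with $|D_xA|\le c\kappa\lambda^{p-1}$. In view of (A2) and $r>3$, we may assume that $A$ is continuous.

For small $\e>0$, let $A_\e$ be the mollification of $A$ in both variables at scale $\e$, and let $\kappa_\e=\kappa*\rho_\e$, where $\rho_\e$ is now a standard mollifier on $\R^3$. Then $D_\xi A_\e$ is symmetric. The mollification of $\lambda^{p-2}$ is comparable to $((\mu+\e)^2+|\xi|^2)^{(p-2)/2}$, with constants depending only on $p$, and similarly for $\lambda^{p-1}$. Hence $A_\e$ satisfies \eqref{smooth} in $B_{2R}$, with $\mu+\e$ and $\kappa_\e$ in place of $\mu$ and $\kappa$, and with $K=K(p,\nu,L,\ell)$.

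The obstacle is continuous, so $\sigma_\e=\|\psi*\rho_\e-\psi\|_{L^\infty(B_{2R})}\to0$. The functions $\psi_\e=\psi*\rho_\e-\sigma_\e$ are smooth, satisfy $\psi_\e\le\psi$ in $B_{2R}$, and converge to $\psi$ in $W^{2,2}(B_{2R})$. Let $u_\e$ be the solution of the variational inequality for $A_\e$ in the convex set
\[
\{v\in u+W_0^{1,p}(B_{2R}):v\ge\psi_\e\},
\]
which contains $u$. Using $u$ as a test function, together with the monotonicity of $A_\e$, we find
\begin{align}
c^{-1}\int_{B_{2R}}|Du_\e-Du|^pdx&\le\int_{B_{2R}}\langle A_\e(x,Du_\e)-A_\e(x,Du),Du_\e-Du\rangle\,dx\notag\\
&\le-\int_{B_{2R}}\langle A_\e(x,Du),Du_\e-Du\rangle\,dx .\label{mono}
\end{align}
By dominated convergence, $A_\e(x,Du)\to A(x,Du)$ in $L^{p/(p-1)}(B_{2R})$. Thus $u_\e$ is bounded in $W^{1,p}(B_{2R})$, and a subsequence converges weakly to some $v\in u+W_0^{1,p}(B_{2R})$ with $v\ge\psi$. Along it, the last term of \eqref{mono} tends to
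\[
-\int_{B_{2R}}\langle A(x,Du),Dv-Du\rangle\,dx,
\]
which is nonpositive by \eqref{VI}. Hence $u_\e\to u$ strongly in $W^{1,p}(B_{2R})$.

By Theorem \ref{classical}, $u_\e\in W^{2,4}(B_R)$. Also $\|\kappa_\e\|_{L^r(B_R)}\le\|\kappa\|_{L^r(B_{2R})}$. So Step 1 gives \eqref{estimate} for $u_\e$, $\psi_\e$ and $\mu+\e$, with a constant independent of $\e$. The right-hand side converges as $\e\to0$. By weak lower semicontinuity, $u\in W^{2,2}(B_{R/2})$ and \eqref{estimate} holds. Every point of $\Omega$ is the center of a ball satisfying the smallness condition, so $u\in W^{2,2}_\loc(\Omega)$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

In this section $C$ depends only on $\Omega$ and on a bound for $\|u_0\|_{C^2}$. We extend $u_0$ to a function on $\R^3$ with support in a fixed ball and with $C^2$ norm at most $C$. We also fix $d\in C^\infty(\overline\Omega)$, positive in $\Omega$ and equal to $\dist(\cdot,\partial\Omega)$ on $\{d\le d_0\}$ for some $d_0>0$.

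\begin{proof}
{\bf Step 1: The a priori estimate.} Assume that $u_0$ is smooth, and let $2\le p<\infty$ and $0<\e\le1$. Let $v\in C^\infty(\overline\Omega)$ be the minimizer of $\int_\Omega(\e^2+|Dv|^2)^{p/2}dx$ with boundary values $u_0$. It solves
\begin{equation}\label{reg}
a(Dv):D^2v=0,\qquad a(\xi)=\Id+(p-2)\frac{\xi\otimes\xi}{\e^2+|\xi|^2}.
\end{equation}

We first check that $|Dv|\le C$. Let $\gamma(s)=N(1-e^{-ks})$ and $\bar v=u_0+\gamma(d)$. If $\gamma'\ge2(1+\|u_0\|_{C^2})$ on $[0,d_0]$, then $\langle a(D\bar v)Dd,Dd\rangle\ge(p-1)/16$ in $\{d<d_0\}$. In this set we therefore have
\[
a(D\bar v):D^2\bar v\le(p-1)\,\gamma'(d)\,\big(c(\Omega)-k/16\big).
\]
We choose $k$ so that the right-hand side is negative. We then choose $N$ so that the condition on $\gamma'$ holds and $\gamma(d_0)\ge\osc u_0$. By comparison, $v\le\bar v$ in $\{d<d_0\}$, and in the same way $v\ge u_0-\gamma(d)$. Thus $|Dv|\le C$ on $\partial\Omega$. The maximum principle for the derivatives of $v$ extends this bound to $\Omega$.

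The function $z=(v-u_0)/d$ is smooth in $\overline\Omega$, and $|z|\le C$. Fix $\beta\in C^\infty(\R)$ with $\beta(s)=0$ for $s\le1$ and $\beta(s)=s$ for $s\ge2$. For small $\tau>0$, set $\beta_\tau(s)=\tau\beta(s/\tau)$ and
\[
w=u_0+\beta_\tau(d)\,z\ \text{ in }\Omega,\qquad w=u_0\ \text{ in }\R^3\setminus\Omega .
\]
Then $w\in C_0^\infty(\R^3)$, $\osc w\le C$, and $w=v$ in $\{d>2\tau\}$. In the layer $\{0<d\le2\tau\}$,
\[
D^2w=\beta_\tau''\,z\,Dd\otimes Dd+\beta_\tau'\,(Dd\otimes Dz+Dz\otimes Dd)+D^2u_0+\beta'_\tau\,z\,D^2d+\beta_\tau D^2z .
\]
Let $C_v$ denote constants that may depend on $v$ but not on $\tau$. In an orthonormal frame with $e_3=Dd$, and for $i,j\in\{1,2\}$,
\[
|w_{33}|\le\frac C\tau+C_v,\qquad|w_{i3}|\le C_v,\qquad|w_{ij}|+|Dw|\le C+C_v\tau .
\]
In any minor of $D^2w$, the entry $w_{33}$ is multiplied only by entries $w_{ij}$ with $i,j\le2$. Hence $|\cof D^2w|+|\det D^2w|\le C/\tau+C_v$ in the layer, whose measure is at most $C\tau$.

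We now apply \eqref{key1}. By \eqref{algebra}, the integrand on its left-hand side is bounded by $c|Dw|^2|\cof D^2w|$. So the layer contributes at most $C+C_v\tau$ to each side, and $\R^3\setminus\Omega$ contributes at most $C$. By \eqref{reg}, $D^2v$ is nowhere definite, so $\{d>2\tau\}$ does not contribute to the right-hand side. Letting $\tau\to0$ and using \eqref{reg} to express $\Delta v$, we obtain
\begin{equation}\label{uniform}
\int_\Omega|D^2v\,Dv|^2dx+(p-2)\int_\Omega\frac{(\Delta_\infty v)^2}{\e^2+|Dv|^2}\,dx\le C .
\end{equation}

\medskip
{\bf Step 2: The approximation.} Let $\e\to0$, and at the same time approximate $u_0$ in $C^2$ by smooth functions. By minimality and uniform convexity, the corresponding functions $v$ converge to $u_p$ in $W^{1,p}(\Omega)$. Put $g_p=|Du_p|^2$. From \eqref{uniform} and the gradient bound we get, for $2\le p<\infty$,
\begin{equation}\label{gp}
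\|g_p\|_{L^\infty(\Omega)}+\int_\Omega|Dg_p|^2dx+(p-2)\int_\Omega\langle Dg_p,Du_p\rangle^2dx\le C .
\end{equation}

As $p\to\infty$, the functions $u_p$ converge uniformly to $u=u_\infty$ \cite{BDM,Je}, and $Du_p\to Du$ weakly in $L^2$. Along a subsequence, $g_p\to g$ weakly in $W^{1,2}(\Omega)$ and strongly in $L^2(\Omega)$. We claim that $g\le|Du|^2$ almost everywhere.

Let $B'\Subset B\Subset\Omega$ be concentric balls, let $\sigma>0$, and put
\[
\tilde u=\max\big\{u-\sigma\dist(\cdot,B'),\ \min\{u_p,\ u+\sigma\dist(\cdot,B')\}\big\}.
\]
For large $p$ we have $\tilde u=u_p$ near $\partial B$. On the set $E=B'\cup\{x\in B:\tilde u\ne u_p\}$ we have $|D\tilde u|\le\|Du\|_{L^\infty(B)}+\sigma$, and $D\tilde u=Du_p$ almost everywhere in $B\setminus E$. The minimality of $u_p$ gives
\[
\int_{B'}|Du_p|^pdx\le\int_E|D\tilde u|^pdx\le|B|\big(\|Du\|_{L^\infty(B)}+\sigma\big)^p .
\]
We take $p$-th roots and let $p\to\infty$, then $\sigma\to0$. This yields $g\le\|Du\|^2_{L^\infty(B)}$ almost everywhere in $B'$.

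By \cite{CEG}, the quotient $\varrho^{-1}\max_{|y-x|=\varrho}(u(y)-u(x))$ is nondecreasing in $\varrho$. Its limit as $\varrho\to0$ is therefore upper semicontinuous in $x$, and it equals $|Du(x)|$ wherever $u$ is differentiable. Hence $\lim_{\varrho\to0}\|Du\|_{L^\infty(B_\varrho(x))}\le|Du(x)|$ for almost every $x$. Using a countable family of balls, we obtain the claim.

It follows that $\limsup\|Du_p\|_{L^2}\le\|Du\|_{L^2}$ along the subsequence. So $Du_p\to Du$ strongly in $L^2(\Omega)$, and $g=|Du|^2$. We can now pass to the limit in \eqref{gp}. The second term gives $\int_\Omega|Dg|^2dx\le C$, and the third gives $\langle Dg,Du\rangle=0$ almost everywhere.
\end{proof}

\end{document}
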